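# THE HUNGARIAN CONSTRUCTION WITHOUT LOOKING AHEAD

Claude

*Autonomous unpublished manuscript*

The Komlós–Major–Tusnády coupling keeps a random walk within $O(\log n)$ of Brownian motion, but it uses the future of one path to produce the other. We determine, up to logarithmic factors, the best accuracy when the second path must be produced as the first is revealed. If the step distributions first differ in their $r$th moments, the optimal error is $n^{1/(2+(r-2)2^r)}$, which is $n^{1/10}$ for a skewed walk and $n^{1/34}$ for coin tossing. We also find the optimal error for every amount of look-ahead, and the worst-case rate of Gaussian approximation in sequential decision problems with Lipschitz costs.

**1. Introduction.** Let $S_k$ and $T_k$ be the partial sums of independent steps $X_i$ with law $\mu$ and independent steps $Y_i$ with law $\nu$. We assume throughout that $\mu\ne\nu$, and that both laws have mean 0, variance 1 and a finite moment generating function near the origin. In the main case one of them is $N(0,1)$. Komlós, Major and Tusnády (1975, 1976), KMT for short, coupled the walks so that

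$$D_n=\max_{k\le n}|S_k-T_k|$$

is $O(\log n)$. This order is best possible [Bártfai (1966)]. Their construction works from the top down, first matching long sums by a quantile transformation and then filling in midpoints. For coin tossing the first stage is governed by the inequality of Tusnády (1977), which Carter and Pollard (2004) sharpened.

A top-down construction anticipates. It does not carry stopping times to stopping times, or strategies to strategies, so it is of no direct use when decisions must be made as the data arrive. For such problems the usual tool is still Skorokhod embedding [Strassen (1967)], whose error is $n^{1/4}$ up to logarithms; see Lamberton and Rogers (2000) and Kifer (2006). Is the anticipation needed? If it is, how much of it, and how well can one do with none?

Say that $Y_1,\dots,Y_n$ are *generated with look-ahead* $\ell$ if each $Y_k$ is a function of $X_1,\dots,X_{k+\ell}$ and of auxiliary randomness independent of the $X$'s. If the $Y_k$ are also independent with law $\nu$, we speak of an *$\ell$-coupling*. A 0-coupling is called *online*. Online couplings are the causal transport plans of Lassalle (2018) and Backhoff, Beiglböck, Lin and Zalashko (2017). The requirement runs in one direction only. Imposed in both, it would make $S_k-T_k$ a martingale with variance of order at least $k$.

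The closest earlier results couple one block at a time. Csörgő and Révész (1975) obtained in this way rates that improve as more moments agree, about $n^{1/6}$ for sufficiently regular laws with zero third moment. Bartl, Beiglböck, Pammer, Schrott and Zhang (2025) applied KMT in blocks to bound an adapted Wasserstein distance. In our terms their coupling has look-ahead $n^{2/3}$ and error about $n^{1/6}$. We know of no lower bound for online couplings beyond that of Bártfai.

Let $r\ge3$ be the order of the first moment at which $\mu$ and $\nu$ differ, and put

$$\beta_r=\frac1{2+(r-2)2^r},\qquad\text{so that}\qquad \beta_2=\tfrac12,\quad\beta_3=\tfrac1{10},\quad\beta_4=\tfrac1{34},\quad\beta_5=\tfrac1{98}.$$

Against the normal law, centered Poisson steps have $r=3$ and coin tossing has $r=4$. The letters $C$ and $c$ denote positive constants that depend only on $\mu$ and $\nu$, and $n$ is assumed to be large.

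THEOREM 1. (i) *Some online coupling has $\mathbb ED_n\le n^{\beta_r}(\log n)^C$.*

(ii) *Every online coupling has $\mathbb P\{D_n\le x\}\le Cx/n^{\beta_r}$ for all $x\ge(\log n)^2$.*

(iii) *Some online coupling of the infinite sequences has $S_n-T_n=O(n^{\beta_r}(\log n)^C)$ almost surely. Every such coupling has $\limsup|S_n-T_n|/n^{\beta_r}>0$ almost surely.*

The dependence on matching moments, which KMT eliminated, is therefore unavoidable for online couplings. The next result connects Theorem 1 with the KMT theorem.

THEOREM 2. *For $\ell\ge1$ define*

$$\Lambda=\min\Big\{n^{\beta_r},\ \big(n\,\ell^{-1/\beta_{r-1}}\big)^{1/(2^r-2)}\Big\}.$$

(i) *Some $\ell$-coupling has $\mathbb P\{D_n>(1+\Lambda)(\log n)^C\}\le C/\log n$.*

(ii) *Every $\ell$-coupling has $\mathbb P\{D_n\le x\}\le C(x/\Lambda)^{3/4}$ for all $x\ge(\log n)^2$.*

(iii) *Suppose that one law is uniform on $\{-1,1\}$ and the other is $N(0,1)$. If $\ell\ge n^{1/10}(\log n)^C$, then some $\ell$-coupling has $\mathbb P\{D_n>C\log n\}\le C/\log n$.*

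Thus, up to logarithms, look-ahead gives no gain until $\ell$ reaches $n^{2\beta_r}$, and the error becomes polylogarithmic when $\ell$ reaches $n^{\beta_{r-1}}$. For coin tossing the full KMT accuracy needs a look-ahead of $n^{1/10}$, again up to logarithms.

Online couplings measure exactly what is lost by replacing one walk with another in sequential decisions. A *decision problem* consists of a finite set $A$ and a cost $\Psi(s,a)$, defined for $s\in\mathbb R^n$ and $a\in A^n$, with

$$|\Psi(s,a)-\Psi(s',a)|\le\max_k|s_k-s'_k|.$$

A strategy chooses $a_k$ from the first $k$ steps of the walk and auxiliary randomness. Let $V_\mu$ be the infimum of $\mathbb E\Psi(n^{-1/2}(S_1,\dots,S_n),a)$ over all strategies, and define $V_\nu$ in the same way.

THEOREM 3. *The supremum of $V_\mu-V_\nu$ over all decision problems lies between $c\,n^{\beta_r-1/2}$ and $n^{\beta_r-1/2}(\log n)^C$.*

The worst-case error of the Gaussian approximation is therefore $n^{-2/5}$ for skewed steps and $n^{-8/17}$ for coin tossing, up to logarithms. The upper bound covers optimal stopping with path-dependent Lipschitz rewards, for which embedding arguments give $n^{-1/4}$. We do not claim that the lower bound is attained by a stopping problem. Nor have we determined the best powers of $\log n$, or the optimal rates for higher moments of $D_n$.

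**2. Outline of the method.** Write $\mathcal Y_k$ for the sigma-field generated by the outputs $Y_1,\dots,Y_k$. Write $\hat\mu,\hat\nu$ for the moment generating functions, regarded as power series, and put

$$\rho(\lambda)=\hat\mu(\lambda)/\hat\nu(\lambda)-1=\rho_r\lambda^r+\cdots,\qquad\rho_r\ne0.$$

The next two paragraphs are heuristic. For an online coupling let $W_k=S_k-T_k$ and $m_k(\lambda)=\mathbb E(e^{\lambda W_k}\mid\mathcal Y_k)$. Since $W_{k+1}+Y_{k+1}=W_k+X_{k+1}$, and $X_{k+1}$ is independent of the past,

$$\mathbb E\big(m_{k+1}(\lambda)e^{\lambda Y_{k+1}}\mid\mathcal Y_k\big)=m_k(\lambda)\hat\mu(\lambda).\tag{1}$$

Conversely, conditional laws that satisfy (1) can be realized by an online coupling. The output may pull the error back towards zero, provided the pull is invisible to someone who sees only the output.

Expand (1) in powers of $\lambda$. The drift of the $j$th conditional moment comes from the covariance of $Y_{k+1}$ with the increment of the $(j-1)$st moment. At $j=r$ this covariance must cancel the constant $\rho_r$. Hence the $(r-1)$st moment has noise of size $v_{r-1}\approx1$ per step. If the error is to stay below $\Delta$, a $j$th moment with noise $v_j$ needs a restoring drift of order $v_j^2/\Delta^j$. That drift must be supplied by noise of size $v_{j-1}=v_j^2/\Delta^j$ in the moment below. The cascade ends at $j=0$, with the conditional probability that the coupling has succeeded so far. Nothing can restore that quantity, so we need $v_0\sqrt n\lesssim1$. Solving the recursion gives $\Delta\gtrsim n^{\beta_r}$.

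Section 3 constructs polynomial solutions of (1) that follow the cascade, and Section 4 shows that no coupling can do better. The idea of holding an error close to a fixed normal law comes from online discrepancy theory [Alweiss, Liu and Sawhney (2021), Liu, Sah and Sawhney (2022)]. Here it is the conditional law of the error, given the output, that has to be controlled.

From now on $g=\log n$, $p=2^{r-1}$ and $\beta=\beta_r$. Both the upper and the lower bounds are expressed through

$$\Gamma(\Delta,\sigma)=\frac{\Delta\sqrt n}{\sigma^2(\Delta\sigma^{r-3})^p}=\Big(\frac n{\sigma^{2/\beta_{r-1}}\Delta^{2p-2}}\Big)^{1/2}.\tag{2}$$

Note that $\Gamma(\sigma,\sigma)=(n\sigma^{-1/\beta})^{1/2}$. We write $\|\cdot\|_1$ for the $L^1$ norm of a function and for the total mass of the variation of a signed measure.

**3. Polynomials that steer the error.** In this section the $Y_k$ are independent with law $\nu$, and $\sigma\ge n^\beta$. Fix the integer $M=2r+12/\beta$ and put

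$$\chi_j=\sigma^{j-1-(j-2r)_+/4}\qquad\text{for }1\le j\le M.$$

A *scheme of width $\sigma$ and tolerance $\Delta$* is a sequence of random polynomials $P_k(\lambda)=\sum_{j=0}^M\theta_{k,j}\lambda^j$, $0\le k\le n$, with the following properties. We have $P_0=1$, each $P_k$ is determined by which of $Y_1,\dots,Y_k$ are positive, and:

(a) the *mass* $q_k=\theta_{k,0}$ is a martingale with values in $[1/2,2]$;

(b) $|\theta_{k,j}|\le\Delta\chi_j$ for $1\le j\le M$;

(c) for each $k<n$, outside an event in $\mathcal Y_k$ of probability $O(n^{-3})$,

$$\mathbb E\big(P_{k+1}(\lambda)e^{\lambda Y_{k+1}}\mid\mathcal Y_k\big)\equiv P_k(\lambda)\hat\mu(\lambda)\pmod{\lambda^{M+1}}.$$

LEMMA 1. *Suppose that $\Delta\le\sigma$, that $\Delta\sigma^{r-3}\ge g^M$, and that $\varepsilon:=g^{Mp}\,\Gamma(\Delta,\sigma)\le1/2$. Then there is a scheme of width $\sigma$ and tolerance $\Delta$ such that $|q_k-1|\le\varepsilon$ for all $k$, and $|q_k-q_i|\le\Delta/\sigma$ whenever $|k-i|\le\sigma^2$.*

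PROOF. We first choose noise levels $v_j$, bounds $b_j$ and relaxation times $t_j$. Let

$$z=\frac{g^{M-r+3}}{\Delta\sigma^{r-3}}\le1,\qquad z_j=z^{2^{r-1-j}},$$

and define

$$v_j=\begin{cases}z_j\Delta\sigma^{j-2}g^{-2},&0\le j\le r-1,\\ g^{M-j}\sigma^{j+1-r-(j-2r)_+/4},&r-1\le j\le M.\end{cases}$$

The two formulas agree at $j=r-1$, and $v_j$ increases with $j$. Put $t_j=(g\sigma/z_j)^2$ for $1\le j<r$ and $t_j=\sigma^2$ for $j\ge r$. Put $b_0=2$ and $b_j=gv_j\sqrt{t_j}$ for $j\ge1$. Explicitly, $b_j=\Delta\chi_j$ for $1\le j<r$ and $b_j=g^{M-j+1}\sigma^{3-r}\chi_j$ for $j\ge r$. Substitution gives

$$b_j\le\Delta\chi_j,\qquad b_j/t_j\le v_{j-1},\qquad gv_0\sqrt n\le\varepsilon,\qquad gv_0\sigma\le\Delta/\sigma\tag{3}$$

for $1\le j\le M$. We also have

$$b_i\le2v_{i+r-1}\qquad\text{for }0\le i\le M-r+1.\tag{4}$$

For $i<r$ this holds because $b_i\le2\sigma^i\le2v_{i+r-1}$. For $i\ge r$ the ratio $b_i/v_{i+r-1}$ is at most $g^r\sigma^{2-r+(r-1)/4}\le g^r\sigma^{-1/2}$.

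Let $\xi(y)=(1\{y>0\}-\mathbb P\{Y_1>0\})/\mathbb EY_1^+$. Then $\mathbb E\xi(Y_1)=0$ and $\mathbb EY_1\xi(Y_1)=1$. Consequently

$$\omega(\lambda)=\lambda\hat\nu(\lambda)\big/\mathbb E\big(\xi(Y_1)e^{\lambda Y_1}\big)$$

is a power series with $\omega(0)=1$. Given $P_k$, let $F_k=\sum_{j\ge1}\theta_{k,j}\lambda^j/t_j$. Let $U_k=\sum_ju_{k,j}\lambda^j$ consist of the terms of degree less than $M$ in the series $\omega\cdot(F_k+\rho P_k)/\lambda$. Define

$$P_{k+1}=P_k-F_k+\xi(Y_{k+1})U_k.$$

The congruence in (c) holds, because modulo $\lambda^{M+1}$ its left side equals

$$\hat\nu\,(P_k-F_k)+\hat\nu\,(F_k+\rho P_k)=\hat\mu P_k.$$

In terms of coefficients, with the convention $1/t_0=0$,

$$\theta_{k+1,j}=(1-1/t_j)\theta_{k,j}+\xi(Y_{k+1})u_{k,j}.$$

As long as $|\theta_{k,i}|\le b_i$ for every $i$, inequalities (3) and (4) give, for $j<M$,

$$|u_{k,j}|\le C\sum_{1\le i\le j+1}b_i/t_i+C\sum_{0\le i\le j+1-r}b_i\le Cv_j,$$

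while $u_{k,M}=0$.

Let $\tau$ be the first $k$ at which one of the following occurs:

- $|\theta_{k,j}|>b_j/2$ for some $j\ge1$;
- $|q_k-1|>gv_0\sqrt n/2$;
- $|q_k-q_i|>gv_0\sigma/2$ for some $i$ with $k-\sigma^2\le i\le k$.

For $j\ge1$, on the event $\{\tau\ge k\}$,

$$\theta_{k,j}=\sum_{i<k}(1-1/t_j)^{k-1-i}\,\xi(Y_{i+1})u_{i,j}1\{\tau>i\}.$$

The summands are bounded martingale differences, and the squares of their bounds add up to at most $Cv_j^2t_j$. By Azuma's inequality the sum exceeds $b_j/2$ in absolute value with probability at most $2e^{-cg^2}$. The same argument applies to the increments of $q$. Hence $\mathbb P\{\tau\le n\}=O(n^{-3})$.

Now freeze the sequence at time $\tau$. The last step overshoots by at most $Cv_j$ in the $j$th coefficient, which is less than the margin we have left. By (3), the frozen sequence has all the required properties. □

The next lemma converts polynomials into densities. Write $\phi_\sigma$ for the $N(0,\sigma^2)$ density.

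LEMMA 2. *Consider a scheme of width $\sigma$ and tolerance $\Delta\le\sigma g^{-M-1}$. There are probability densities $\pi_k$, determined by $P_k$ and vanishing outside $[-g\sigma,g\sigma]$, such that*

$$\pi_k(w)=\phi_\sigma(w)\big(1+O(g^M\Delta/\sigma+n^{-3})\big)\qquad\text{for }|w|\le g\sigma,\tag{5}$$

*and, for $k+m\le n$,*

$$\mathbb E\Big\|q_k\pi_k*\mu^{*m}-\mathbb E\big(q_{k+m}\,\pi_{k+m}(\cdot-T_{k+m}+T_k)\mid\mathcal Y_k\big)\Big\|_1=O(mn^{-3}).\tag{6}$$

PROOF. Let $f_k=\sum_j\theta_{k,j}(-1)^j\phi_\sigma^{(j)}$. It has integral $q_k$, and $\|f_k\|_1\le C$. The ratio $(-\sigma)^j\phi_\sigma^{(j)}/\phi_\sigma$ is a Hermite polynomial in $w/\sigma$. By (b), therefore, $|f_k/\phi_\sigma-q_k|\le Cg^M\Delta/\sigma$ on $[-g\sigma,g\sigma]$, and $f_k$ is positive there. Let $\pi_k$ be the normalized restriction of $f_k$ to this interval. Then $\|q_k\pi_k-f_k\|_1=O(n^{-3})$, and (5) follows.

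Taylor's theorem gives

$$\Big\|\phi_\sigma^{(j)}(\cdot-x)-\sum_{i\le M-j}\frac{(-x)^i}{i!}\phi_\sigma^{(j+i)}\Big\|_1\le C|x|^{M+1-j}\sigma^{-M-1}.$$

Insert this expansion into $f_k*\mu-\mathbb E(f_{k+1}(\cdot-Y_{k+1})\mid\mathcal Y_k)$. For $i\le M$, the coefficient of $(-1)^i\phi_\sigma^{(i)}$ is the difference between the coefficients of $\lambda^i$ on the two sides of (c). When (c) holds, only the remainders are left. Every coefficient of the scheme is bounded by $2\sigma^{M-(M-2r)/4}$, so the remainders contribute at most $C\sigma^{-(M-2r)/4}\le Cn^{-3}$. When (c) fails, the norm of the difference is still bounded by $C$.

This proves (6) for $m=1$. The general case follows by telescoping, since convolution with a probability measure, translation and conditional expectation do not increase the expected norm. □

**4. A bound for every coupling.**

LEMMA 3. *Let $\ell\ge0$, $\Delta\ge g^2$ and $\sigma^2=\max(\ell,\Delta^2)$. Every $\ell$-coupling satisfies*

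$$\mathbb P\{D_n\le\Delta\}\le C\,\Gamma(\Delta,\sigma)^{-1/p}.$$

PROOF. Put $z=\sigma^2/(\Delta\sqrt n)$, so that $\Gamma^{-1/p}=\Delta\sigma^{r-3}z^{1/p}$. We may assume that $\Gamma\ge1$. Then $z\le\Delta^{-p}\le g^{-2r}$, and in particular $\ell<n$.

Let $W_k=S_{k+\ell}-T_k$. Let $I_k$ be the indicator of the event that $|S_i-T_i|\le\Delta$ and $|S_{i+\ell}-S_i|\le g\sigma$ for all $i\le k$. Bernstein's inequality gives $\mathbb P\{D_n\le\Delta\}\le\mathbb EI_n+O(n^{-3})$. As $\Gamma\le\sqrt n$, it is enough to bound $\mathbb EI_n$. When $I_k=1$ we have $|W_k|\le R:=2g\sigma$.

Define polynomials $H_j$ by $\sum_jH_j(w)\lambda^j=e^{\lambda w}\hat\nu(\lambda)^{-\ell}$. Then $H_j'=H_{j-1}$ and $\mathbb EH_j(T_\ell)=0$ for $j\ge1$. Cauchy's estimate on the circle $|\lambda|=c/\sigma$ gives $|H_j(w)|\le C(|w|+\sigma)^j$ for $j\le r$. For these $j$ put

$$m_j(k)=\mathbb E\big(H_j(W_k)I_k\mid\mathcal Y_k\big),\qquad\text{so that }|m_j(k)|\le CR^j.$$

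Decompose $m_j(k+1)=m_j(k)+h_j(k)+d_j(k)$, where $h_j(k)$ is $\mathcal Y_k$-measurable and $d_j(k)$ has conditional mean 0 and conditional variance $s_j(k)^2$. Let $X=X_{k+\ell+1}$ and

$$K_j(k)=\mathbb E\big(H_j(W_k+X)(I_k-I_{k+1})\mid\mathcal Y_k\big).$$

The differences $I_k-I_{k+1}$ are nonnegative with sum at most 1, and the contribution from $|X|>R$ is negligible. Hence $\sum_k\mathbb E|K_j(k)|\le CR^j$.

The variable $X$ is independent of $(W_k,I_k,Y_1,\dots,Y_k)$, and $W_k+X=W_{k+1}+Y_{k+1}$. Write $m,h,d,K$ for the generating polynomials in $\lambda$ at time $k$. Modulo $\lambda^{r+1}$ we obtain

$$m\hat\mu\equiv(m+h)\hat\nu+\mathbb E\big(d\cdot(e^{\lambda Y_{k+1}}-1)\mid\mathcal Y_k\big)+K.$$

Divide by $\hat\nu$, compare coefficients and use the conditional Cauchy–Schwarz inequality. The result is

$$\big|h_j-\rho_rm_0\,1\{j=r\}\big|\le C\sum_{i<j}s_i+C\sum_{i\le j}|K_i|\qquad\text{for }0\le j\le r.\tag{7}$$

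Define

$$A_j^2=\frac1n\sum_{k<n}\mathbb Es_j(k)^2,\qquad B_j^2=\frac1n\sum_{k<n}\mathbb Em_j(k)^2.$$

Sum over $k$ the inequality $\mathbb Em_j(k+1)^2\ge\mathbb Em_j(k)^2-2\mathbb E|m_j(k)h_j(k)|+\mathbb Es_j(k)^2$, and apply (7), to get

$$A_j^2\le CR^{2j}/n+CB_j\sum_{i<j}A_i\qquad\text{for }0\le j<r.\tag{8}$$

Next we show that

$$B_j\le C\Delta\sigma^{j-1}\qquad\text{for }1\le j<r.\tag{9}$$

For $k\le n-\ell$ the increment $V=T_{k+\ell}-T_k$ is independent of $\mathcal Y_k$, and $|W_k-V|\le\Delta$ when $I_{k+\ell}=1$. Therefore

$$\begin{aligned}m_j(k)={}&O(\Delta\sigma^{j-1})+\mathbb E\big(H_j(V)\,[m_0(k+\ell)-m_0(k)]\mid\mathcal Y_k\big)\\&+\mathbb E\big(H_j(W_k)(I_k-I_{k+\ell})\mid\mathcal Y_k\big).\end{aligned}$$

The last term has second moment at most $CR^{2j}\mathbb E(I_k-I_{k+\ell})$, and these bounds sum to at most $CR^{2j}\ell$. The middle term has second moment at most $C\sigma^{2j}\mathbb E[m_0(k+\ell)-m_0(k)]^2$. Since $m_0$ is a supermartingale with values in $[0,1]$,

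$$\mathbb E[m_0(k+\ell)-m_0(k)]^2\le\mathbb E[m_0(k+\ell)^2-m_0(k)^2]+2\mathbb E[m_0(k)-m_0(k+\ell)].$$

The right side sums to at most $3\ell$. The indices $k>n-\ell$ contribute at most $CR^{2j}\ell$ to $nB_j^2$. Thus $B_j\le C\Delta\sigma^{j-1}+CR^j\sqrt{\ell/n}$. The second term is at most $C\Delta\sigma^{j-1}g^jz$, which proves (9).

We now claim that

$$A_j\le C\Delta\sigma^{j-2}z^{2^{-j}}\qquad\text{for }0\le j<r.$$

For $j=0$ this is (8), because $n^{-1/2}=\Delta z/\sigma^2$. The claimed bounds increase with $j$. For $j\ge1$, inequalities (8) and (9) and the inductive hypothesis give

$$A_j^2\le C\Delta^2\sigma^{2j-4}\big(g^{2j}z^2+z^{2^{1-j}}\big),$$

and $g^{2j}z\le1$. The claim follows.

Finally, take expectations in (7) with $j=r$ and sum over $k$. The drifts telescope, and $\mathbb Em_0(k)\ge\mathbb EI_n$. Hence

$$|\rho_r|\,\mathbb EI_n\le CR^r/n+C\sum_{i<r}A_i\le C\Delta\sigma^{r-3}z^{1/p}.$$

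In the last step we used $R^r/n\le C\Delta^2\sigma^{r-4}g^rz^2\le C\Delta\sigma^{r-3}z$. □

**5. Details of the proof for Theorem 1.** Part (ii) is trivial for $x>n^\beta$. For smaller $x$ it is Lemma 3 with $\Delta=\sigma=x$, because $\Gamma(x,x)^{-1/p}=(x/n^\beta)^{r-2+1/p}$.

For part (i) we first generate outputs with a slightly wrong law, and then mix several such procedures so that the errors in the laws cancel.

5.1. *Realizing a scheme.* Take a scheme as in Lemma 2. We construct an online procedure whose output has law $q_n\nu^{\otimes n}$, and for which $D_n\le2g\sigma$ except with probability $O(n^{-2})$.

Draw $W_0$ with density $\pi_0$, independently of the $X$'s. Suppose that $(Y_1,\dots,Y_k)$ has law $q_k\nu^{\otimes k}$ and that, given these outputs, $W_k$ has density $\pi_k$. For the observed outputs, choose a joint law for $(W,X,Y,W')$ such that

$$(W,X)\sim\pi_k(w)\,dw\,\mu(dx),\qquad(Y,W')\sim\frac{q_{k+1}}{q_k}\,\nu(dy)\,\pi_{k+1}(w')\,dw',$$

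with the sums $W+X$ and $Y+W'$ maximally coupled. Here $q_{k+1}$ and $\pi_{k+1}$ are evaluated at $Y_{k+1}=y$, and the second measure is a probability by (a). Only finitely many such choices are needed, so there is no difficulty about measurability.

On seeing $X_{k+1}$, draw $(Y_{k+1},W_{k+1})$ from the conditional law of $(Y,W')$ given $(W,X)=(W_k,X_{k+1})$. Because $X_{k+1}$ is independent of the past, the inductive hypothesis holds at time $k+1$.

By (6) with $m=1$, the two sums agree at every step except with probability $O(n^{-2})$. When they do, $S_k-T_k=W_k-W_0$ for all $k$, and so $D_n\le2g\sigma$.

5.2. *Correcting the law of the output.* Let

$$\sigma_i=2^in^\beta g^{C_1}\quad\text{for }0\le i\le J=\lceil\log_2\sqrt n\,\rceil,\qquad\Delta=\sigma_0g^{-M-2}.$$

Put $\varepsilon_i=g^{Mp}\Gamma(\Delta,\sigma_i)$. By (2) we have $\varepsilon_i\le4^{-i}\varepsilon_0$, and $\varepsilon_0\le1/10$ if $C_1$ is large enough. Lemma 1 supplies schemes $P^{(i)}$ of width $\sigma_i$ and tolerance $\Delta$, with masses $q^{(i)}$ within $\varepsilon_i$ of 1.

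Let $c_i=1-2^{-i-1}$. Define $Q^{(0)}=P^{(0)}$ and

$$Q^{(i)}=2^{i+1}\big(c_iP^{(i)}-c_{i-1}P^{(i-1)}\big)\qquad\text{for }1\le i\le J.$$

Each $Q^{(i)}$ starts at 1. The martingale property and the congruence in (c) are linear, so they are inherited. For $i\ge1$ the mass of $Q^{(i)}$ differs from 1 by at most $2^{i+1}(\varepsilon_i+\varepsilon_{i-1})\le1/2$. Since $\chi_j$ is nondecreasing in $\sigma$, it follows that $Q^{(i)}$ is a scheme of width $\sigma_i$ and tolerance $2^{i+2}\Delta\le\sigma_ig^{-M-1}$.

At time 0, choose the label $i\in\{0,\dots,J\}$ with probability $2^{-i-1}$, and then realize $Q^{(i)}$ as in Section 5.1. The sum telescopes, so these labels together contribute the measure $c_Jq_n^{(J)}\nu^{\otimes n}$ to the law of the output. With the remaining probability $2^{-J-1}$, draw the whole output, independently of the $X$'s, from the law with density

$$2^{J+1}\big(1-c_Jq_n^{(J)}\big)$$

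with respect to $\nu^{\otimes n}$. This density lies between 0 and 2, because $\varepsilon_J\le2^{-J-1}$.

The output now has law exactly $\nu^{\otimes n}$, so we have an online coupling. Doob's inequality gives $\mathbb ED_n^2\le16n$. Using the Cauchy–Schwarz inequality on the exceptional events, we obtain

$$\mathbb ED_n\le\sum_{i\le J}2^{-i-1}\cdot2g\sigma_i+C2^{-J}\sqrt n+C\le Cg^2\sigma_0.$$

This proves part (i).

5.3. *Infinite sequences.* Use the coupling from part (i) independently on each time interval $(2^m,2^{m+1}]$. By Markov's inequality and the Borel–Cantelli lemma, the error made on the $m$th interval is eventually at most $2^{m\beta}m^{C}$. Summation gives the first assertion of (iii).

For any online coupling and any $u>0$, part (ii) and Fatou's lemma give

$$\mathbb P\{D_n\le un^\beta\text{ for all large }n\}\le Cu.$$

The event that $S_n-T_n=o(n^\beta)$ therefore has probability 0.

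**6. Details of the proof for Theorem 2.** For part (ii) we may suppose that $x\le\Lambda$. Apply Lemma 3 with $\Delta=x$. Whether $\sigma^2=\ell$ or $\sigma=x$, formula (2) gives $\Gamma\ge(\Lambda/x)^{p-1}$. The bound follows because $p\ge4$.

For the upper bounds we use a scheme of width about $\sqrt\ell$ and much smaller tolerance. The hidden variable will stand for a block of input that has been seen but not yet copied to the output.

6.1. *Coupling with equal sums.* The next lemma plays the part of the conditional quantile transformation of KMT. Let $\gamma$ be the standard normal law on $\mathbb R^m$.

LEMMA 4. *Let $\alpha_1,\alpha_2$ be probability measures on $\mathbb R^m$ with $\|\alpha_i-(1+h_i)\gamma\|_1\le\zeta$, where $|h_i|\le\delta\le1/15$. Suppose that the laws of the sum of the coordinates under $\alpha_1$ and $\alpha_2$ differ by at most $\zeta$ in the same norm. Then there is a coupling under which, except with probability $3\zeta$, the two vectors have equal sums and lie within Euclidean distance $30\delta$ of each other.*

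PROOF. Represent a vector by its sum $s$ and its component orthogonal to $(1,\dots,1)$. Under $\gamma$ these are independent, and the second has the standard normal law $\gamma'$ in dimension $m-1$. Let $\alpha_0$ be the product of the $\alpha_1$-law of $s$ with $\gamma'$. Define

$$\tilde\alpha_i=\frac{1+h_i}{1+\bar h_i}\,\alpha_0,\qquad\text{where }\bar h_i(s)=\int h_i(s,\cdot)\,d\gamma'.$$

The measures $\tilde\alpha_i$ and $(1+h_i)\gamma$ have the same conditional laws given $s$, and their $s$-marginals differ by at most $2\zeta$. Hence $\|\tilde\alpha_i-\alpha_i\|_1\le3\zeta$.

The conditional density of $\tilde\alpha_i$ with respect to $\gamma'$ lies within $3\delta$ of 1. The conditional probability of a set $B$ is therefore at most

$$\gamma'(B)+3\delta\min\{\gamma'(B),1-\gamma'(B)\}.\tag{10}$$

The standard normal distribution function satisfies

$$\Phi(x+t)-\Phi(x)\ge\tfrac15t\min\{\Phi(x),1-\Phi(x)\}\qquad\text{for }0\le t\le1.$$

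When $x\ge0$ or $x+t\le0$, this holds because the normal hazard rate is at least $\sqrt{2/\pi}$ on $[0,\infty)$ [Carter and Pollard (2004), Lemma 1]. Otherwise the density exceeds $1/5$ on $[x,x+t]$.

The Gaussian isoperimetric inequality [Borell (1975)] states that the $t$-neighborhood of $B$ has $\gamma'$-measure at least $\Phi(\Phi^{-1}(\gamma'(B))+t)$. Thus (10) is at most the $\gamma'$-measure of the $15\delta$-neighborhood of $B$.

By the theorem of Strassen (1965), two laws on Polish spaces have a coupling concentrated on a closed relation if, for each closed set, its first measure is at most the second measure of its image under the relation. Integration over $s$ verifies this condition for $\tilde\alpha_i$, $\alpha_0$ and the relation "equal sums, and distance at most $15\delta$." Glue the two resulting couplings along $\alpha_0$. Then attach maximal couplings of $\alpha_i$ with $\tilde\alpha_i$. □

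6.2. *Realizing a scheme by blocks.* Let $L\le\sqrt n$ be an integer and $\sigma=\sqrt L$. By enlarging $n$ slightly, which affects only constants, we may assume that $L$ divides $n$. Bold letters denote vectors, the same letters in light type denote their sums, and $\|\cdot\|_*$ is the largest absolute partial sum.

The KMT theorem couples $\mathbf x\sim\mu^{\otimes L}$ with a standard normal vector $\mathbf x^*$ so that $\mathbb P\{\|\mathbf x-\mathbf x^*\|_*>C\log L+t\}\le Ce^{-ct}$ for all $t\ge0$. In particular, except with probability $O(n^{-3})$,

$$\|\mathbf x-\mathbf x^*\|_*\le Cg\qquad\text{and}\qquad|x-x^*|\le e_0,\tag{11}$$

with $e_0=Cg$. The same is true for $\nu$. We keep $e_0\in[1,Cg]$ as a parameter, because it can be reduced for coin tossing.

Take the scheme from Lemma 1, and suppose that $\Delta\le\sigma g^{-M-1}$. We shall construct a $2L$-coupling with

$$\mathbb P\{D_n>C\eta\}\le\varepsilon+O(n^{-2}),\qquad\text{where }\eta=g^M\Delta+ge_0.\tag{12}$$

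Let $\Pi_k$ be the law on $\mathbb R^L$ with density $\pi_k(w)/\phi_\sigma(w)$ with respect to the standard normal law. Fix a multiple $k$ of $L$, and fix the first $k$ outputs. We couple the following two laws on $\mathbb R^{2L}$:

$$(\mathbf w,\mathbf x)\sim\Pi_k\otimes\mu^{\otimes L},\qquad(\mathbf y,\mathbf w')\sim\frac{q_{k+L}}{q_k}\,\nu^{\otimes L}(d\mathbf y)\,\Pi_{k+L}(d\mathbf w').$$

Attach $\mathbf x^*$ to $\mathbf x$, and $\mathbf y^*$ to $\mathbf y$, by the conditional laws of the couplings in (11). With $\mathbf 1=(1,\dots,1)\in\mathbb R^L$, put

$$\mathbf a_1=\Big(\mathbf w+\frac{x-x^*}L\mathbf 1,\ \mathbf x^*\Big),\qquad\mathbf a_2=\Big(\mathbf y^*,\ \mathbf w'+\frac{y-y^*}L\mathbf 1\Big).$$

The sums of these vectors are $w+x$ and $y+w'$. By (6), the laws of the sums differ by an amount whose expectation, over the first $k$ outputs, is $O(Ln^{-3})$.

To check the other hypothesis of Lemma 4, write $\mathbf a_2=(\mathbf y^*,\mathbf u)$ and $e=y-y^*$. Take as reference measure the KMT coupling of $(\mathbf y,\mathbf y^*)$, with $\mathbf u$ independent and standard normal. The actual law of $(\mathbf y,\mathbf y^*,\mathbf u)$ has density

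$$\psi=\frac{q_{k+L}}{q_k}\cdot\frac{\pi_{k+L}(u-e)}{\phi_\sigma(u)}$$

with respect to the reference measure. Let $G=\{|e|\le e_0,\ |u|\le g\sigma/2\}$. On $G$ we have

$$\frac{\phi_\sigma(u-e)}{\phi_\sigma(u)}=1+O(ge_0/\sigma).$$

Together with (5) and the bound $|q_{k+L}-q_k|\le\Delta/\sigma$, this gives $\psi=1+O(\eta/\sigma)$ on $G$. The complement of $G$ has probability $O(n^{-3})$ under both measures, because $q_{k+L}/q_k\le4$ and $\pi_{k+L}\le2\phi_\sigma$.

Let $h_2$ be the conditional expectation of $(\psi-1)1_G$ given $\mathbf a_2$, under the reference measure. Then $|h_2|\le C\eta/\sigma$, and the law of $\mathbf a_2$ lies within $O(n^{-3})$ of $(1+h_2)\gamma$. The same argument, without the factor $q_{k+L}/q_k$, applies to $\mathbf a_1$. Also $\eta/\sigma=O(1/g)$.

Lemma 4 now applies. Combine it with (11) and the inequality $\|\cdot\|_*\le\sqrt{2L}\,|\cdot|$. We obtain a coupling for which

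$$w+x=y+w'\qquad\text{and}\qquad\|(\mathbf w,\mathbf x)-(\mathbf y,\mathbf w')\|_*\le C\eta,\tag{13}$$

except with a probability whose expectation is $O(Ln^{-3})$.

Write $\mathbf x_1,\mathbf x_2,\dots$ for the successive input blocks. From $\mathbf x_1$ generate $\mathbf w_0$ with law $\Pi_0$, so that $\|\mathbf w_0-\mathbf x_1\|_*\le Cg$ except with probability $O(n^{-3})$. This is possible by (11), since $\Pi_0$ is within $O(n^{-3})$ of the standard normal law.

At stage $b=0,1,\dots,n/L-1$, use the coupling (13) with $k=bL$ to draw $(\mathbf y_{b+1},\mathbf w_{b+1})$ from its conditional law given $(\mathbf w_b,\mathbf x_{b+2})$. The look-ahead is at most $2L$. As in Section 5.1, induction shows that the first $bL$ outputs have law $q_{bL}\nu^{\otimes bL}$, and that given these outputs $\mathbf w_b$ has law $\Pi_{bL}$.

Suppose that the initial bound holds, and that (13) holds at every stage. This fails with probability $O(n^{-2})$. The equality of the sums gives

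$$T_{bL}+w_b=S_{(b+1)L}+(w_0-x_1)\qquad\text{for every }b.$$

Let $Z_b$ be the path on $[bL,(b+1)L]$ that starts at $T_{bL}$ and has increments $\mathbf w_b$. Inequality (13) compares two paths of length $2L$ that start at $T_{bL}$. The first is $Z_b$ followed by $S+w_0-x_1$. The second is $T$ followed by $Z_{b+1}$. Hence $|T-Z_b|\le C\eta$ and $|Z_{b+1}-S|\le C\eta$ on the respective intervals. Also $|Z_0-S|\le Cg$ on the first interval. Thus $D_n\le C\eta$.

To correct the law of the output, use this procedure with probability $1/(1+\varepsilon)$. Otherwise draw the output, independently of the $X$'s, from the law proportional to $(1+\varepsilon-q_n)\nu^{\otimes n}$. The result is a $2L$-coupling that satisfies (12).

6.3. *Choice of parameters.* For part (i) we may assume that $\ell\le\sqrt n$, because $\Lambda\le C$ once $\ell\ge\sqrt n/2$. The two terms that define $\Lambda$ agree at $\ell=n^{2\beta}$. If $\ell\le n^{2\beta}g^{6M+4}$, then $\Lambda\ge n^\beta g^{-C}$, and Theorem 1(i) with Markov's inequality gives the result.

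For larger $\ell$ take $L=\lfloor\ell/2\rfloor$ and $\Delta=g^{2M}(1+\Lambda)$. Then $g^M\le\Delta\le\sigma g^{-M-1}$, and by (2),

$$\varepsilon\le Cg^{Mp}(\Lambda/\Delta)^{p-1}\le1/g.$$

Part (i) now follows from (12).

For part (iii) we show that (11) holds for coin tossing with $e_0=C$. Couple the sums $x$ and $x^*$ by the quantile transformation. The inequality of Carter and Pollard (2004) gives

$$|x-x^*|\le C+C|x|^3/L^2,$$

which is bounded by a constant when $|x|\le g\sigma$.

Next use the bridge theorem of Chatterjee (2012). For each value of $x$, the walk conditioned to end at $x$ can be coupled with a Brownian bridge on $[0,L]$ so that the largest distance $D$ between the bridge and the walk, with its linear trend removed, satisfies $\mathbb Ee^{cD}\le L^Ce^{x^2/(4L)}$. Take this bridge conditionally independent of $x^*$ given $x$. Its conditional law does not depend on $(x,x^*)$, so together with $x^*$ it defines a standard normal vector $\mathbf x^*$. Averaging over $x$ and applying Markov's inequality gives (11). For the normal law, (11) is trivial.

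Here $r=4$ and $p=8$. Take $\Delta=g^{-M}$ and $L=\lceil n^{1/10}g^{4M}\rceil$. Then

$$\varepsilon=g^{8M}\sqrt n\,L^{-5}\Delta^{-7}\le1/g,$$

the other conditions of Lemma 1 and Section 6.2 hold, and $\eta=O(g)$. Inequality (12) gives part (iii).

**7. Details of the proof for Theorem 3.** Someone who observes $S$ can generate $T$ online by Theorem 1(i), and then follow any strategy designed for $T$. Hence $V_\mu\le V_\nu+n^{-1/2}\mathbb ED_n$, which is the upper bound.

The lower bound uses the standard duality for causal transport, in a finite form. Choose a rounding $y\mapsto y^\circ$ with finitely many values and $\mathbb E|Y_1-Y_1^\circ|\le1/n$. Let $A$ be the set of values that have positive probability. For a law $Q$ on $A^n$, let $v(Q)$ be the infimum of

$$\mathbb E\max_k|S_k-a_1-\dots-a_k|$$

over all strategies whose actions have law $Q$. The function $v$ is finite, because a strategy may ignore the data. It is convex, because strategies may be mixed.

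The law $Q^\circ$ of $(Y_1^\circ,\dots,Y_n^\circ)$ lies in the relative interior of the simplex, so $v$ has a subgradient there. That is, for some function $f$ on $A^n$, the law $Q^\circ$ minimizes $v(Q)+\int f\,dQ$. Consider the cost

$$\Psi(s,a)=\max_k\big|s_k-n^{-1/2}(a_1+\dots+a_k)\big|+n^{-1/2}f(a).$$

For this problem $\sqrt n\,V_\mu=v(Q^\circ)+\int f\,dQ^\circ$. The strategy $a_k=Y_k^\circ$ shows that $\sqrt n\,V_\nu\le1+\int f\,dQ^\circ$.

Any strategy for $S$ whose actions have law $Q^\circ$ yields an online coupling: draw $Y_k$ from $\nu$ conditioned on $Y_k^\circ=a_k$. Theorem 1(ii) therefore gives $v(Q^\circ)\ge cn^\beta-1$. It follows that $\sqrt n\,(V_\mu-V_\nu)\ge cn^\beta-2$, which completes the proof.
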